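\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{pb}{Problem}
\theoremstyle{remark}
\newtheorem*{Rmk}{Remark}
\newtheorem*{Rmks}{Remarks}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\om{\omega}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\x{\times}
\newcommand\sub{\subseteq}
\newcommand\wo{\setminus}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\Ham{\operatorname{Ham}}
\newcommand\id{\operatorname{id}}
\newcommand\supp{\operatorname{supp}}
\newcommand\A{\mathcal A}
\newcommand\LL{\mathcal L}
\newcommand\RR{\mathcal R}
\newcommand\TT{\mathcal T}
\newcommand\VV{\mathcal V}
\newcommand\WW{\mathcal W}

\title[Analytic coisotropic submanifolds]{Real-analytic coisotropic submanifolds with zero displacement energy}
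\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $4\le k\le n-1$. We show that $\R^{2n}$, and every real-analytic symplectic $2n$-manifold, contains a closed real-analytic coisotropic submanifold of codimension $k$ that can be displaced with arbitrarily small Hofer energy. Its Chekanov--Hofer pseudometric vanishes identically. Hence the rigidity conjectures of Ginzburg and Usher fail in the real-analytic category.

The displacement requires a family of loops whose symplectic area is zero on one side of a wall and positive on the other. In spite of the identity theorem, a pair of cusps produces such a family. We also prove that a closed coisotropic submanifold is Hamiltonian isotopic to a real-analytic one exactly if it is transversely analytic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $(M,\om)$ be a symplectic manifold and $N\sub M$ a coisotropic submanifold, so that $TN^\om\sub TN$. The bundle $TN^\om$ is tangent to the \emph{characteristic foliation} of $N$. Throughout, ``closed'' means compact and without boundary, and ``analytic'' means real-analytic.

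Our sign convention is $\om(X_H,\cdot)=dH$, and cotangent bundles carry the form $dq\wedge dp$. We write $\phi_H^t$ for the flow of $H$ and put $\phi_H:=\phi_H^1$. The maps $\phi_H$ with $H\in C_c^\infty([0,1]\x M)$ form the group $\Ham(M)$. It carries the Hofer norm
\[\|\phi\|:=\inf\Big\{\int_0^1(\max H_t-\min H_t)\,dt\ \Big|\ \phi_H=\phi\Big\}.\]
For a closed submanifold $N$ and $\phi\in\Ham(M)$ we define
\begin{align*}
e(N)&:=\inf\big\{\|\psi\|\,\big|\,\psi\in\Ham(M),\ \psi(N)\cap N=\emptyset\big\},\\
\delta_N(\phi)&:=\inf\big\{\|\psi\|\,\big|\,\psi\in\Ham(M),\ \psi(N)=\phi(N)\big\}.
\end{align*}
These are the \emph{displacement energy} of $N$ and the \emph{Chekanov--Hofer distance} from $N$ to $\phi(N)$. Following \cite{UsSub}, we call $N$ \emph{CH-rigid} if $\delta_N(\phi)=0$ implies $\phi(N)=N$, and \emph{weightless} if $\delta_N\equiv0$. This article deals with the following question.

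\begin{pb} Does every closed analytic coisotropic submanifold of $\R^{2n}$ have positive displacement energy? Is it CH-rigid?
\end{pb}

At both ends of the range of codimensions the answer is yes, and analyticity is not needed. For connected hypersurfaces it rests on the energy--capacity inequality \cite{Ho,LM}; see \cite[Theorem 1.1]{UsSub}. For Lagrangian submanifolds it is due to Yu.~Chekanov \cite{Ch1,Ch2}. V.~Ginzburg \cite[Section 1.1]{Gi} conjectured that the displacement energy of a closed coisotropic submanifold is positive in general. M.~Usher \cite[Conjecture 1.2]{UsSub} conjectured that every such submanifold of a geometrically bounded manifold is CH-rigid. The Problem is the analytic case of these conjectures in $\R^{2n}$.

In intermediate codimension, rigidity has been proved under strong conditions on the characteristic foliation. Subject to hypotheses on $M$, the displacement energy is positive if $N$ is stable \cite{Gi,Ke,UsDepth} or if the leaves are the fibres of a fibration \cite{ZiCoiso}. In the second case $N$ is also CH-rigid \cite{UsSub}. In the other direction, V.~Ginzburg and B.~G\"urel \cite{GG} used smooth plugs to show that \emph{leafwise} intersections need not survive Hofer-small maps.

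Analyticity is a restriction of a different kind. The holonomy of an analytic foliation obeys the identity theorem, so it cannot be switched on by a cut-off function. For foliations of codimension one this is a real obstruction, by A.~Haefliger's theorem \cite{Ha}. Our first result says that it does not make coisotropic submanifolds rigid.

\begin{thm}[weightless analytic coisotropic submanifolds]\label{thm:main}
Let $4\le k\le n-1$, let $(M,\om)$ be a connected analytic symplectic manifold of dimension $2n$, and let $U\sub M$ be open and nonempty. Then $U$ contains a closed connected analytic coisotropic submanifold $N$ of codimension $k$ that is weightless and satisfies $e(N)=0$.
\end{thm}

\begin{Rmks}
\begin{itemize}
\item With $M=\R^{2n}$, both parts of the Problem have a negative answer for every $n\ge5$, already in dimension $\dim N=n+1$.
\item By \cite{Ho}, such an $N\sub\R^{2n}$ has neighbourhoods of arbitrarily small Hofer--Zehnder capacity.
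\item Every symplectic manifold has an analytic structure for which $\om$ is analytic \cite{KL}.
\end{itemize}
\end{Rmks}

\begin{Rmk}[small codimension]
The proof also gives analytic examples of codimension $3$ in $\C P^m\x\R^6$, $m\ge1$. We do not decide the Problem in codimensions $2$ and $3$.
\end{Rmk}

To produce analytic submanifolds we use the following criterion. Roughly, $N$ is \emph{transversely analytic} if its local symplectic quotients have analytic structures that are preserved by holonomy. The definition is given in Section \ref{sec:prelim}.

\begin{thm}[analytic representatives]\label{thm:analytic}
Let $N$ be a closed coisotropic submanifold of an analytic symplectic manifold $M$. There exists $\phi\in\Ham(M)$ such that $\phi(N)$ is an analytic submanifold if and only if $N$ is transversely analytic.
\end{thm}

The proof of Theorem \ref{thm:analytic} uses F.~Ziltener's symplectic submanifold $\wt M\sub M\x N$, in which the diagonal copy of $N$ is Lagrangian \cite{ZiC0}. A transverse analytic structure on $N$ makes $\wt M$ analytic. This reduces the theorem to the approximation of a Lagrangian submanifold.

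For Theorem \ref{thm:main} we start from a function $y$ on $T:=\C P^m$ and a family of Lagrangian surfaces $L_y\sub\R^4$. These define the coisotropic submanifold $\{(x,z)\mid z\in L_{y(x)}\}$ of $T\x\R^4$. We arrange that a certain loop in $L_y$ bounds a disk in $L_y$ for $y<-\frac12$, has area zero for $y\le0$, and has positive area for $y>0$. After multiplying by a circle, we use this loop to push the submanifold to one side of the circle wherever $y>0$.

The push is cheap over any subset of $T$ that a Hofer-small map sends into the region where the disk exists. A large holonomy group allows us to cover a fixed ball in $T$ by the regions of positivity of two cheap pushes. This disjoins a piece of the submanifold, and weightlessness spreads from there along the leaves.

The obstacle is that the area of the loop generates its holonomy. It must therefore be analytic in $y$ wherever $L_y$ varies smoothly. We get around this by letting $L_0$ have two circles of cusps. A cusp contributes a term of order $|y|^{5/6}$ to the area, with coefficients of different absolute value for $y<0$ and $y>0$. Two cusps can thus cancel on one side only.

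\begin{Rmk}[ingredients]
The rigid locus, which we use to spread weightlessness, is due to Usher \cite{UsSub}. The passage from positive Hamiltonian loops to displacement in a product with a circle goes back to L.~Polterovich \cite{PoDiam}, and the commutator estimate to Ya.~Eliashberg and Polterovich \cite{EP}. At $y=-\frac12$ our loop becomes a vanishing cycle in the sense of S.~P.~Novikov \cite{No}. The exponent $\frac56$ of a cusp is classical; see for example \cite{BGK}.
\end{Rmk}

\section{Transverse analytic structures and the rigid locus}\label{sec:prelim}

Let $N\sub M$ be coisotropic. A \emph{local reduction} of $N$ is a submersion $\pi$ from an open subset of $N$ to an analytic symplectic manifold $(P,\om_P)$, such that $\pi^*\om_P=\om|_N$. Near a common point of their domains, two local reductions differ by a unique symplectic germ. We call them \emph{compatible} if all these germs are analytic. A \emph{transverse analytic structure} on $N$ is a maximal family of compatible local reductions whose domains cover $N$. We call $N$ \emph{transversely analytic} if it admits one.

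By the analytic Frobenius theorem, an analytic coisotropic submanifold carries such a structure. These structures pull back under submersions that preserve the restricted two-forms. We will also use the following fact, which is proved by transporting charts along leaves.

\begin{Rmk}[slices]
Let $O\sub N$ be open and let $P\sub O$ be a symplectic submanifold, transverse to the leaves, that meets every leaf of $O$. Fix an analytic structure on $P$ for which $\om|_P$ is analytic. Then at most one transverse analytic structure on $O$ induces it. Such a structure exists if all holonomy germs from $P$ to $P$ are analytic.
\end{Rmk}

Our local reductions will mostly arise as follows. Let $T$ be a closed analytic symplectic manifold, $X$ a connected manifold, and $S:T\x X\to\R$ a smooth function such that the functions $S_q:=S(\cdot,q)$ Poisson commute. On $T\x T^*X$ we have
\[\phi_S(x,q,p)=\big(\phi_{S_q}(x),\,q,\,p-d_qS(x,q)\big).\]
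Hence the graph $\{p=d_qS\}$ is coisotropic, each of its leaves projects diffeomorphically onto $X$, and
\begin{equation}\label{eq:red}
(x,q,p)\mapsto\phi_{S_q}(x)
\end{equation}
is a local reduction. The same holds over any open subset of $T$ that is invariant under the flows of the $S_q$.

Assume now that $N$ is closed and has positive codimension. Since the Hofer norm is conjugation invariant, we have
\[\delta_N(\phi\psi)\le\delta_N(\phi)+\delta_N(\psi),\qquad \delta_N(\phi^{-1})=\delta_N(\phi)\le\|\phi\|.\]
Thus the zero set of $\delta_N$ is a group containing the stabilizer of $N$. The \emph{rigid locus} of $N$ is the compact set
\[R_N:=\big\{z\in N\,\big|\,\phi(z)\in N\text{ whenever }\delta_N(\phi)=0\big\}.\]
The next lemma is based on \cite[Section 4]{UsSub}.

\begin{lemma}[rigid locus]\label{le:R}
\begin{enumerate}[(i)]
\item $R_N$ is a union of leaves. It is preserved by every symplectomorphism of $M$ that preserves $N$.
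\item $\delta_N$ vanishes on $\Ham(M\wo R_N)$. In particular, $N$ is weightless if $R_N=\emptyset$. This is the case if some $\phi$ with $\delta_N(\phi)=0$ displaces $N$.
\item Let $O\sub M$ be open and let $H_j\in C_c^\infty(M)$ satisfy $\sup_{R_N}|H_j|\to0$ and $\phi_{H_j}(R_N)\cap O=\emptyset$. Then $R_N\cap O=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): Conjugation by a symplectomorphism that preserves $N$ leaves $\delta_N$ unchanged. The flows of functions vanishing on $N$ preserve $N$ and act transitively on each leaf.

(ii): The sets $\phi^{-1}(M\wo N)$ with $\delta_N(\phi)=0$ cover $M\wo R_N$. The group $\Ham(\phi^{-1}(M\wo N))$ is conjugate under $\phi$ to a subgroup of the stabilizer, so $\delta_N$ vanishes on it. By the fragmentation lemma \cite{Ba}, these groups generate $\Ham(M\wo R_N)$.

(iii): Choose $\eps_j>\sup_{R_N}|H_j|$ tending to $0$, and smooth functions $\theta_j:\R\to[-2\eps_j,2\eps_j]$ that are the identity on $[-\eps_j,\eps_j]$. Since $H_j$ is conserved, $\psi_j:=\phi_{\theta_j\circ H_j}$ agrees with $\phi_{H_j}$ on $R_N$. For $\phi\in\Ham(O)$ we get $\psi_j^{-1}\phi\psi_j\in\Ham(M\wo R_N)$. Hence $\delta_N(\phi)\le2\|\psi_j\|\to0$. Every point of $O$ is moved off $N$ by such a $\phi$.
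\end{proof}

\section{Proof of Theorem \ref{thm:analytic}}

Write $\dim M=2n$ and $\dim N=n+m$. We need the following result.

\begin{lemma}[{Ziltener \cite[Lemma 4]{ZiC0}}]\label{le:Zi}
There is a submanifold $\wt M\sub M\x N$ of dimension $2n+2m$ on which $\om\oplus(-\om)$ restricts to a symplectic form $\wt\om$, and which contains $\wt N:=\{(z,z)\mid z\in N\}$ as a Lagrangian submanifold.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
If $\phi(N)$ is analytic, we pull its transverse analytic structure back to $N$.

Conversely, fix such a structure on $N$. For each of its local reductions $\pi:O\to P$ consider
\[\id\x\pi:\wt M\cap(M\x O)\to M\x P.\]
This map pulls $\om\oplus(-\om_P)$ back to $\wt\om$. Since the dimensions agree, it is a local diffeomorphism. Two such maps differ locally by $\id\x\gamma$ with $\gamma$ analytic. They therefore define an analytic structure on $\wt M$, for which $\wt\om$ and the projection to $M$ are analytic.

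By Lemma \ref{le:Lag} below there is a $C^1$-small exact Lagrangian isotopy $(\wt N_t)_{t\in[0,1]}$ from $\wt N$ to an analytic submanifold. By $C^1$-smallness we may write
\[\wt N_t=\{(\iota_t(z),z)\mid z\in N\}\]
with embeddings $\iota_t:N\to M$. Since $\wt N_t$ is Lagrangian, we have $\iota_t^*\om=\om|_N$. Hence $N_t:=\iota_t(N)$ is coisotropic. The submanifold $N_1$ is the embedded projection of $\wt N_1$, so it is analytic.

Exactness of the isotopy means that $\om(\partial_t\iota_t,d\iota_t\,\cdot)=df_t$ for a smooth family of functions $f_t$ on $N$. Choose a compactly supported $H$ with $H_t\circ\iota_t=f_t$. Then $X_{H_t}\circ\iota_t-\partial_t\iota_t$ takes values in $TN_t^\om\sub TN_t$. It follows that $\phi_H(N)=N_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We begin with the pair of cusps. Fix a smooth function $b:\R\to[0,\infty)$ with support in $(6,7)$ and integral $1$. Cube roots are real.

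\begin{lemma}[one-sided area]\label{le:cusp}
There exist $c>0$ and a continuous function $w:[-1,1]\x\R\to\R$ with the following properties.
\begin{enumerate}[(i)]
\item We have $w(y,r)=0$ if $y\le-\frac15$ or $|r|\ge7$, and
\begin{equation}\label{eq:h}
h(y):=\int_\R w(y,r)\,dr=c\max(y,0)^{5/6}.
\end{equation}
\item The graph $Y$ of $w$ is a smooth surface. The only critical points of $y|_Y$ are $(0,\pm3,0)$.
\item Restrict to $|y|<\frac1{16}$. Then $Y$ is analytic where $\big||r|-3\big|<2$. Where $\big||r|-3\big|>1$, the function $w$ is smooth, and its integrals over compact $r$-intervals in this set are analytic in $y$.
\end{enumerate}
\end{lemma}

Every positive multiple of $w$ has the same properties.

\begin{proof}
The integral
\[J(y):=\int_\R\big((y-r^2)^{1/3}+|r|^{2/3}\big)\,dr\]
converges, since the integrand is $O(|r|^{-4/3})$. Rescaling $r$ gives $J(y)=J(\pm1)|y|^{5/6}$ for $\pm y>0$. We have $J(1)>0>J(-1)$ and
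\[J(1)+J(-1)=\frac13\int_0^1\!\!\int_\R\big(|y-r^2|^{-2/3}-(y+r^2)^{-2/3}\big)\,dr\,dy>0.\]
Hence $\ell:=-J(-1)/J(1)$ lies in $(0,1)$, and
\begin{equation}\label{eq:J}
J(y)+\ell J(-y)=c\max(y,0)^{5/6},\qquad c:=(1-\ell^2)J(1)>0.
\end{equation}
Choose $\chi\in C_c^\infty((-3,3))$ equal to $1$ on $[-2,2]$. The difference
\begin{equation}\label{eq:diff}
J(y)-\int_\R\chi(r)(y-r^2)^{1/3}dr
\end{equation}
equals a constant plus $\int(1-\chi)\big((y-r^2)^{1/3}+|r|^{2/3}\big)dr$. It therefore extends holomorphically to $|y|<4$.

Choose a smooth function $\mu(y)$ that is positive for $y<-\frac1{16}$ and zero otherwise. Let $u_\pm(y,r)$ be the unique real solution of
\begin{equation}\label{eq:u}
u^3+\mu(y)u=\pm y-r^2.
\end{equation}
This equation defines a smooth surface, on which the origin is the only critical point of $y$. The function $u_\pm$ is smooth where $|r|>1$ or $y<-\frac1{16}$. We define
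\[w_0(y,r):=\chi(r+3)\,u_+(y,r+3)+\ell\,\chi(r-3)\,u_-(y,r-3).\]
For $y\ne0$ the graphs of $w_0(y,\cdot)$ form a smooth family of smooth curves. Hence
\[\varrho(y):=\int_\R w_0(y,r)\,dr-c\max(y,0)^{5/6}\]
is smooth for $y\neq0$. By (\ref{eq:J}) and (\ref{eq:diff}), it is analytic for $|y|<\frac1{16}$.

Finally, choose a smooth function $\chi_1(y)$ that vanishes for $y\le-\frac15$ and equals $1$ for $y\ge-\frac18$. We put
\[w(y,r):=\chi_1(y)\big(w_0(y,r)-\varrho(y)b(r)\big).\]
The cut-off functions vary only where $u_\pm$ is smooth, and $\supp b$ is disjoint from the support of $w_0(y,\cdot)$. Properties (i)--(iii) follow.
\end{proof}

Let $m\ge1$ and let $T:=\C P^m$ be the symplectic quotient of the unit sphere in $\C^{m+1}$. We define
\[y:T\to[-1,1],\quad y([x_0:\dots:x_m]):=\frac{2|x_0|^2}{|x|^2}-1,\qquad x_*:=[0:1:0:\dots:0].\]
Every number in $(-1,1)$ is a regular value of $y$. The next lemma provides the holonomy group.

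\begin{lemma}[holonomy group]\label{le:group}
There exist analytic functions $G_1,\dots,G_l$ on $T$ and an open neighbourhood $\Omega$ of $x_*$ with the following properties. Let $\eps'>0$ and let $\Gamma$ be the group generated by the maps $\phi_{G_j}^{\eps'}$.
\begin{enumerate}[(i)]
\item Every orbit of $\Gamma$ is dense.
\item For every $\eta>0$ there are $f_1,f_2\in C^\infty(T,[-\eta,\eta])$ and $g_1,g_2\in\Gamma$ such that, for all $x\in\Omega$,
\begin{equation}\label{eq:g}
\max_{i=1,2}y\big(g_i^{-1}\phi_{f_i}(x)\big)<-\tfrac78,\qquad \max_{i=1,2}y\big(g_i^{-1}(x)\big)>0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal P_d$ be the space of real functions $P(x,\bar x)/|x|^{2d}$, where $P$ is a polynomial of bidegree $(d,d)$. Let the $G_j$ consist of a basis of $\mathcal P_2$ and the same basis multiplied by $\sqrt2$. Denote by $\overline\Gamma$ the $C^0$-closure of $\Gamma$ in the homeomorphism group, and by $\mathfrak g$ the set of smooth functions whose flow lies in $\overline\Gamma$. By the product formulas for the flow of a sum and of a bracket, $\mathfrak g$ is a Lie algebra. It contains $\mathcal P_2$, because $\Z+\sqrt2\,\Z$ is dense in $\R$. The subspace $\mathcal P_1$ generates the action of $SU(m+1)$. This proves (i).

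The complexification of $\bigcup_d\mathcal P_d$ is the sum of the spaces of spherical harmonics of bidegree $(j,j)$. These are irreducible under $SU(m+1)$, and the $j$-th one contains $\zeta^j$, where $\zeta:=x_0\bar x_1/|x|^2$. For $j\ge1$ the bracket $\{y\zeta,\zeta^j\}$ is a nonzero multiple of $\zeta^{j+1}$. By induction, $\mathfrak g$ contains every $\mathcal P_d$.

Let $\xi$ be a multiple of $\operatorname{Re}\zeta$ such that $y(\phi_\xi^t(x_*))=-\cos t$. For a smooth function $F$ we have
\begin{equation}\label{eq:shear}
\phi_{F\circ\xi}^{\pm1}(x)=\phi_\xi^{\pm F'(\xi(x))}(x).
\end{equation}
Approximating $F'$ by polynomials, we see that $\phi_{F\circ\xi}\in\overline\Gamma$. Choose $\Omega$ so small that $y<-\frac78$ on $\overline\Omega$, and $y\circ\phi_\xi^t>0$ on $\overline\Omega$ whenever $2\le|t|\le3$. We put
\[f_1:=\eta\sin(3\xi/\eta),\qquad f_2:=\eta\cos(3\xi/\eta).\]
At each point, one of the two times in (\ref{eq:shear}) has absolute value in $[3/\sqrt2,3]$. Hence (\ref{eq:g}) holds on $\overline\Omega$ with $\phi_{f_i}$ in place of $g_i$. It persists if $g_i\in\Gamma$ is $C^0$-close to $\phi_{f_i}$.
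\end{proof}

We now construct a model of codimension two. We identify $\R^2$ with $\C$ and write
\[E:=\{|q|<3\},\qquad E':=\{1<|q|<3\},\qquad B_\rho:=\{|p|<\rho\}.\]
We view $E\x B_\rho$ as a subset of $T^*\R^2$, with base point $z_*:=(q_*,0)$, $q_*:=-2$. On $E'$ we use the angle
\[r:=4\arg q\in(-4\pi,4\pi].\]
The form $dr$ is globally defined, and $|dr|\le4$.

\begin{prop}[model]\label{prop:model}
There exist an open ball $W\sub\R^4$, a closed connected transversely analytic coisotropic submanifold $N_0\sub T\x W$ of codimension $2$, and a symplectic chart $E\x B_\rho\sub W$, such that the following holds.
\begin{enumerate}[(i)]
\item In $\{y<-\frac34\}\x E\x B_\rho$, the submanifold $N_0$ is given by $p=0$.
\item In $T\x E'\x B_\rho$ it is given by $p=w(y,r)\,dr$. Here $w$ is as in Lemma \ref{le:cusp}, and $|w|,\ h(y)b(r)\le\rho/40$.
\item There are a neighbourhood $D$ of $z_*$ and a group $\Gamma$ as in Lemma \ref{le:group}, such that for every $g\in\Gamma$ some $\wh g\in\Ham(T\x W)$ preserves $N_0$ and equals $g\x\id$ on $T\x D$.
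\item There is a compact set $Z\sub N_0$ that contains every leaf missing $T\x\{z_*\}$. Moreover, there are an open set $O\supseteq Z$ and functions $H_j\in C_c^\infty(T\x W)$ with $\max_Z|H_j|\to0$ and $\phi_{H_j}(Z)\cap O=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in $\R^4=\C^2$, with $\om=-d\lambda$. All supports will lie in a fixed compact set, and $W$ is any ball containing it.

\smallskip
\textbf{Lagrangian surfaces.} Put $\Pi_j:=e^{\mathrm ij\pi/3}\R^2$ for $j=1,2,3$. By Lemma \ref{le:surface} below there is a compact connected Lagrangian surface $\Sigma\sub\{|z|\ge1\}$, nonorientable of genus at least $2l+1$, that meets $\{|z|\le2\}$ in the three \emph{collars} $\Pi_j\cap\{1\le|z|\le2\}$. Its boundary consists of the unit circles $c_j\sub\Pi_j$.

Let $\Delta:=\{\zeta\in\C\mid|\zeta|\le1\}/\pm1$. For $X\sub\Delta$ we define
\[\Lambda(X):=\big\{\zeta v\,\big|\,[\zeta]\in X,\ v\in\R^2,\ |v|=1\big\}.\]
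The map $(\zeta,v)\mapsto\zeta v$ pulls $\om$ back to the area form in $\zeta$. Hence an arc in $\Delta\wo\{0\}$ gives a Lagrangian annulus, and an arc ending radially at $0$ gives a Lagrangian disk.

Choose an embedded cross $X_0\sub\Delta$ with vertex in the interior of $\Delta\wo\{0\}$. We require that its four legs end radially, in this cyclic order, at $0$ and at the boundary points corresponding to $c_1,c_3,c_2$. We also require that $X_0=\{a_1a_2=0\}$ in Darboux coordinates near the vertex. Let $\chi_0$ be a cut-off function with small support, equal to $1$ near $0$. For small $\nu$ we deform $X_0$ in this chart to
\[X_\nu:=\{a_1a_2=\nu\,\chi_0(a_1)\chi_0(a_2)\},\]
and we put $L^\nu:=\Sigma\cup\Lambda(X_\nu)$. For $\nu\ne0$ this is a closed connected Lagrangian surface. It is obtained from $\Sigma$ by attaching a disk and an annulus, which we call the \emph{neck}. After a quarter turn of the coordinates, if necessary:
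\begin{itemize}
\item for $\nu<0$ the disk fills $c_1$, and the neck joins $c_2$ to $c_3$;
\item for $\nu>0$ the disk fills $c_2$, and the neck joins $c_1$ to $c_3$.
\end{itemize}
Let $\A(\nu)$ be the integral of $\lambda$ along a path with fixed ends that runs through the neck towards $c_3$. Computing the area under $X_\nu$, we see that on either side of $0$ it has the form $C_0+C_1\nu\pm\nu\log|\nu|$.

Fix a Weinstein chart for a neighbourhood of $\Sigma$ in $L^0$. In it fix a compact disk bundle $\WW$ over $\Sigma$ that meets $L^\nu$ only in $\Sigma$, for all small $\nu$. Let $\beta$ be a one-form $\beta_0(|z|)\,d|z|$, supported in the interior of the third collar, with $\int\beta_0=1$. Choose a smooth nondecreasing function $\theta$ that is the identity on $[-\frac1{16},\frac1{16}]$ and locally constant outside $[-\frac18,\frac18]$. For small $\eps>0$ we define
\begin{equation}\label{eq:theta}
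\nu(y):=\eps\,\theta(y+\tfrac12),\qquad \vartheta(y):=\A\big(\eps(y+\tfrac12)\big)-\A(\nu(y)).
\end{equation}
The function $\vartheta$ is smooth, vanishes for $|y+\frac12|\le\frac1{16}$, and is analytic for $y>-\frac38$. It tends to $0$ uniformly with $\eps$. Fix $\eps$ so that the graph of $\vartheta(y)\beta$ lies fibrewise in the interior of $\WW$ for all $y$.

Put $L_\pm:=L^{\nu(\pm1)}$. By the relative form of Weinstein's neighbourhood theorem, our chart extends to Weinstein charts on neighbourhoods of $\WW\cup L_+$ and of $\WW\cup L_-$. In $L_-$ the disk filling $c_1$ and the first collar form a closed disk. We identify its interior with $E$, in such a way that the open collar becomes $E'$. For small $\rho$ this gives the chart $E\x B_\rho$, with $E'\x B_\rho\sub\WW$.

\smallskip
\textbf{Annuli.} The surface $\Sigma$ is the connected sum of $l$ tori and a nonorientable surface with three boundary circles. In the $j$-th torus choose a nonseparating annulus $A_j$. In $L_+$ choose a simple closed curve that passes once through the neck and returns through the nonorientable summand. By leading it through a crosscap, if necessary, we make it two-sided. It then has a neighbourhood
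\[A=S^1\x(-12,12),\quad\text{with coordinates }(s,r),\]
disjoint from the $A_j$. We choose it so that $A\cap E'=\{|r|<12\}$, the two meanings of $r$ agree there, and $\beta|_A$ is pulled back from $S^1$. The union of $A$ and the $A_j$ does not separate $L_+$. For each $j$ there is an orientation-preserving loop $\gamma_j$ in $\Sigma$, based at $q_*$, that crosses $A_j$ once and avoids $\overline A$, $\supp\beta$ and the other $\overline{A_i}$.

\smallskip
\textbf{The submanifold.} Scale the function $w$ of Lemma \ref{le:cusp} so that the bounds in (ii) hold and the following graphs lie in our charts. We define $L_y$ to be the graph over $L^{\nu(y)}$ of
\[\vartheta(y)\beta+w(y,r)\,dr.\]
The second term is supported in $A$. It is nonzero only if $y>-\frac15$, in which case $L^{\nu(y)}=L_+$.

The set $\LL:=\{(y,z)\mid z\in L_y\}$ is a smooth $3$-manifold. Indeed, near the vertex it is a circle bundle over $\{a_1a_2=\eps(y+\frac12)\}$. Over $A$ it is given by
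\begin{equation}\label{eq:overA}
(y,r,p_r)\in Y,\qquad p_s\,ds=\vartheta(y)\beta.
\end{equation}
Elsewhere the $L_y$ form a smooth family of surfaces. The critical points of $y|_\LL$ form one circle at level $-\frac12$ and two circles at level $0$. These levels are regular for $y:T\to[-1,1]$. Therefore
\[N_1:=\{(x,z)\in T\x\R^4\mid z\in L_{y(x)}\}\]
is a closed submanifold of codimension $2$. Away from the critical circles it has the form $\{p=d_qS(y,q)\}$ in suitable Darboux coordinates. It is thus coisotropic on a dense set, and hence everywhere.

\begin{claim}\label{claim:an} $N_1$ has a transverse analytic structure that induces the standard structure on $T\x\{z_*\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:an}]
We treat three open sets.

\emph{The set $y\neq-\frac12,0$.} Let $S$ be a local function on $\LL$ with $dS=\lambda+\sigma\,dy$. By (\ref{eq:red}), the map $(x,z)\mapsto\phi_y^{\sigma(y(x),z)}(x)$ is a local reduction. Each leaf covers a surface $L_y$, so it meets $T\x\{z_*\}$. Continuing $S$ around a family of loops $\gamma_y\sub L_y$ based at $z_*$ adds the function $\int_{\gamma_y}\lambda$ of $y$ to it. The corresponding holonomy is therefore the time-one map of minus this function. By (\ref{eq:h}) and (\ref{eq:theta}), we have
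\[\int_{\gamma_y}\lambda=\mathrm{const}+n_1\A\big(\eps(y+\tfrac12)\big)+n_2h(y),\]
where the integers $n_1,n_2$ count the passages through the neck and across $A$. This function is analytic away from $-\frac12$ and $0$. The remark on slices now gives the structure.

\emph{The set $|y+\frac12|<\frac1{16}$.} Here $\vartheta$ and $w$ vanish. Where $L_y$ does not depend on $y$, we use the projection to $T$. Near the vertex we pull back the structure of the analytic hypersurface $\{a_1a_2=\eps(y+\frac12)\}\sub T\x\R^2$. Along a leg on the $a_1$-axis we use (\ref{eq:red}) with
\[S=\eps(y+\tfrac12)\int\chi_0(a_1)\,\frac{da_1}{a_1},\]
and similarly on the other axis. Where $\chi_0=1$, this local reduction is analytic on the hypersurface. Where $\chi_0=0$, it is the projection followed by a fixed map $\phi_y^t$. Hence these local reductions are compatible.

\emph{The set $|y|<\frac1{16}$.} Outside the two bands $\big||r|-3\big|\le1$ in $A$, we use (\ref{eq:red}) with $S$ a local primitive of $\vartheta\beta+w\,dr$ that vanishes at a fixed point of $L_+$. By Lemma \ref{le:cusp}(iii), each $S_q$ is an analytic function of $y$. These local reductions are therefore compatible.

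Over the wider bands $\big||r|-3\big|<2$, let $B(s)$ be a local primitive of $\beta$. By (\ref{eq:overA}), the map
\[(x,s,p_s,r,p_r)\mapsto\big(\phi_{B(s)\vartheta(y)}(x),r,p_r\big)\]
is a submersion to the analytic hypersurface $\{(y(x),r,p_r)\in Y\}\sub T\x\R^2$, and it preserves the two-forms. We pull back the structure of this hypersurface. On the overlap $1<\big||r|-3\big|<2$, the function $w$ is analytic. There the earlier local reductions are this submersion followed by the analytic map (\ref{eq:red}) for a primitive of $w\,dr$. So they are compatible with the new ones.

All three structures induce the standard one on $T\x\{z_*\}$. Every leaf in an overlap meets this slice, so they agree on the overlaps. Claim \ref{claim:an} follows.
\end{proof}

Let $\beta_j$ be a closed one-form with compact support in $A_j$ and integral $1$ along $\gamma_j$. For small $\eps'>0$ we define $N_0$ by replacing $T\x A_j\sub N_1$ with the graph
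\[\{p=\eps'G_j(x)\beta_j\}\sub T\x\WW,\qquad j=1,\dots,l.\]
This is again coisotropic. Over $A_j$ the projection to $T$ belongs to the structure of Claim \ref{claim:an}, because $A_j$ is joined to $q_*$ within the region where $L_y$ is the zero section. Let $B_j$ be a primitive of $\beta_j$ on $A_j$. Near $\partial A_j$, the local reduction $\phi_{G_j}^{\eps'B_j(q)}(x)$ differs from the projection by a fixed analytic map. Hence $N_0$ is transversely analytic. Statements \textbf{(i)} and \textbf{(ii)} hold by construction.

\smallskip
We prove \textbf{(iii)}. Choose a time-dependent vector field $\xi_t$ on $\Sigma$, supported near $\gamma_j$, that drags $q_*$ around $\gamma_j$. Since $\gamma_j$ preserves orientation, we may arrange that its time-one map is the identity near $q_*$. The Hamiltonian
\[\big\langle p-\eps'G_j(x)\beta_j,\ \xi_t(q)\big\rangle,\]
cut off in $p$ inside $\WW$ and away from the graph, vanishes on $N_0$. Its flow thus preserves $N_0$. In the local symplectic coordinates
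\[\big(\phi_{G_j}^{\eps'B_j(q)}(x),\ q,\ p-\eps'G_j(x)\beta_j\big)\]
this flow is, near $N_0$, the identity times the cotangent lift of the flow of $\xi_t$. Along $\gamma_j$ the primitive $B_j$ increases by $1$. So the time-one map equals $\phi_{G_j}^{-\eps'}\x\id$ on $T\x D$, for some neighbourhood $D$ of $z_*$. One $D$ works for all $j$. Taking products gives (iii).

\smallskip
We prove \textbf{(iv)}. Let $\Lambda_0$ be the closed disk in $L^0$ over the leg from $0$ to the vertex. We put
\[Z_1:=\{y=-\tfrac12\}\x\Lambda_0,\quad Z_2:=\{y=0\}\x\big(L_0\text{ over }\{|r|\le3\}\sub A\big),\]
and $Z:=Z_1\cup Z_2$. Every leaf of $N_0$ contains a point that does not lie over any $A_j$. Remove the $A_j$ from $L_y$, and for $y=-\frac12,0$ also remove the disk or band just specified. What remains is connected, contains $z_*$, and is free of critical points. Paths in it lift to leaves. Hence every leaf not contained in $Z$ meets $T\x\{z_*\}$. Since $N_0\wo Z$ is dense, this also shows that $N_0$ is connected.

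Prolonging the leg through the vertex, we enlarge $\Lambda_0$ to an open Lagrangian disk. Some compactly supported vector field on this disk moves $\Lambda_0$ off itself in time one. It is the restriction of $X_{H'}$ for a function $H'\in C_c^\infty(\R^4)$ that vanishes on the disk. We multiply $H'$ by a function of $y$ that equals $1$ near $-\frac12$ and is supported in $|y+\frac12|<\frac18$.

Next choose smooth functions $w_j(r)$ converging uniformly to $w(0,r)$. Let $H_j''$ be $7(p_r-w_j(r))$ times a fixed cut-off function. We take the latter to be supported over $A$ and in $|y|<\frac18$, and equal to $1$ near $\{y=0\}\x(L_0\text{ over }\{|r|\le11\})$. Then $H''_j\to0$ uniformly on $Z_2$. For large $j$ its flow on $Z_2$ keeps $p_r-w_j(r)$ constant, and in time one it moves $Z_2$ into $\{4\le r\le10\}$.

The functions $H_j:=H'+H_j''$, for large $j$, and a small neighbourhood $O$ of $Z$ satisfy (iv). The proof of Proposition \ref{prop:model} is complete.
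\end{proof}

We now multiply by a circle. On $\R^2\wo\{0\}$ we use the coordinate $\tau:=\pi|\cdot|^2-3$ and an angle $t\in\R/\Z$, so that the area form is $dt\wedge d\tau$. Let $C:=\{\tau=0\}$. Let $\D$ be an open disk about $0$ that contains $\{\tau\le3\}$ and in which $C$ is displaceable. We put
\[M':=T\x W\x\D,\qquad N':=N_0\x C.\]
We extend symplectomorphisms of $T$ and of $T\x W$ to $M'$ by the identity on the other factors. The two open halves of $M'$ are denoted by
\[M_1':=\{0<t<\tfrac12\},\qquad M_2':=\{\tfrac12<t<1\}.\]

For $i=1,2$ choose a smooth loop $\alpha_i:\R/\Z\to\R^2$, supported in the $t$-interval of $M_i'$, such that $q_*+\alpha_i(t)$ runs once, monotonically and counterclockwise, around $\{|q|=2\}$. We shrink $D$ so that it is open and its points satisfy
\[|q-q_*|<\tfrac12,\qquad|p|<\rho/4,\qquad|\langle p,\dot\alpha_i(t)\rangle|<1\quad\text{for all }t,i.\]
For such $q$ let $b_i(q,t)$ be the value of the form $b(r)\,dr$ on $\dot\alpha_i(t)$ at the point $q+\alpha_i(t)$. This point winds once, monotonically, around the origin. Hence
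\begin{equation}\label{eq:bi}
b_i\ge0,\qquad\int_0^1b_i(q,t)\,dt=1.
\end{equation}

\begin{lemma}[one-sided push]\label{le:push}
For $i=1,2$ and every $\kappa>0$ there exists $\RR_i\in\Ham(M')$, supported in $M_i'\cap\{y\ge-\frac78\}$, with the following property. If $(q,p)\in D$, $|\tau|\le1$ and $\RR_i(x,q,p,t,\tau)\in N'$, then
\[\big|\tau-h(y(x))\,b_i(q,t)\big|\le\kappa.\]
\end{lemma}

\begin{proof}
Let $0<\kappa'\le\rho/80$. The continuous function $h(y)b(r)-w(y,r)$ has integral zero in $r$. We mollify it and integrate in $r$. This gives a smooth function $Q(y,r)$, vanishing for $y\le-\frac14$ and for $|r|\ge8$, such that
\begin{equation}\label{eq:Q}
|w+\partial_rQ-hb|\le\kappa'.
\end{equation}
In particular $|\partial_rQ\,dr|\le\rho/4$ on $E'$. Multiply $Q$ by a function in $C_c^\infty(E'\x B_\rho)$ that equals $1$ near $\{\frac32\le|q|\le\frac52,\ |p|\le\rho/2\}$. Let $\Theta$ be the resulting time-one map on $T\x W$. It preserves $y$, and it is the identity on $T\x D$ and on $\{y<-\frac14\}$. On $\{\frac32\le|q|\le\frac52,\ |p|\le\rho/4\}$ it fixes $q$ and replaces $p$ by $p-\partial_rQ\,dr$.

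Let $K$ be $\langle p,\alpha_i(t)\rangle$ times a function in $C_c^\infty(E\x B_\rho\x(-3,3))$ that equals $1$ near $\{|q|\le\frac52,\ |p|\le\rho/4,\ |\tau|\le2\}$. Put $\TT:=\phi_K$. For $(q,p)\in D$ and $|\tau|\le1$ we have
\begin{equation}\label{eq:T}
\TT(x,q,p,t,\tau)=\big(x,\ q+\alpha_i(t),\ p,\ t,\ \tau-\langle p,\dot\alpha_i(t)\rangle\big).
\end{equation}
Let $\chi_-(y)$ equal $1$ for $y\le-\frac78$ and be supported in $y<-\frac34$. By Proposition \ref{prop:model}(i), the function $\chi_-(y)K$ vanishes on $N'$. Hence $\TT_-:=\phi_{\chi_-K}$ preserves $N'$. We define
\[\RR_i:=\TT_-^{-1}\,\Theta\,\TT\,\Theta^{-1}.\]
The maps $\TT$ and $\TT_-$ are supported in $M_i'$, preserve $y$, and agree on $\{y<-\frac78\}$. So $\RR_i$ has the required support.

Suppose that $\RR_i$ sends a point as in the statement to $N'$. Then so does $\Theta\TT$. By (\ref{eq:T}) and Proposition \ref{prop:model}(ii), this means that
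\[p=(w+\partial_rQ)\,dr\ \text{ at }q+\alpha_i(t),\qquad\tau=\langle p,\dot\alpha_i(t)\rangle.\]
By (\ref{eq:Q}) we obtain $|\tau-hb_i|\le4\kappa'\max|\dot\alpha_i|$. It remains to choose $\kappa'$ small.
\end{proof}

The maps $\RR_i$ need not be Hofer-small. The next proof replaces two conjugates of them by commutators that are.

\begin{lemma}[cheap disjunction]\label{le:disj}
Let $V\sub\Omega\x D$ be compact and $\eta>0$. There exists $\Psi\in\Ham(M')$ such that $\|\Psi\|\le9\eta$ and $\Psi(V\x C)\cap N'=\emptyset$.
\end{lemma}

\begin{proof}
Choose $f_i,g_i$ as in Lemma \ref{le:group}(ii). Choose a smooth function $h_0$ with $0\le h_0\le h$ that is positive for $y>0$. On the open set $\VV:=\Omega\x D\x\{|\tau|<1\}$ we define
\[F:=\sum_{i=1,2}h_0\big(y(g_i^{-1}x)\big)\,b_i(q,t),\qquad\overline F:=\int_0^1F\,dt.\]
By (\ref{eq:g}) and (\ref{eq:bi}) we have $F\ge0$ and $\overline F>0$.

Let $G\in C_c^\infty(\VV)$ agree near $V\x C$ with the $t$-periodic function $\int_0^t(\overline F-F)$. There its flow satisfies $\dot\tau=F-\overline F$. On $V\x C$ we have $\tau-F\le0$. At a point of equality $F$ is minimal, so $dF=0$, and the derivative of $\tau-F$ along the flow is $-\overline F<0$. By compactness, $\tau-F<0$ on $\phi_G^s(V\x C)$ for all small $s>0$. We fix $s$ and then $\kappa>0$ such that
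\begin{equation}\label{eq:below}
\|\phi_G^s\|\le\eta,\qquad\tau<F-\kappa\ \text{ on }\phi_G^s(V\x C)\sub\VV.
\end{equation}

Apply Lemma \ref{le:push} with this $\kappa$. We define
\[\RR_i':=\wh g_i\,\RR_i\,\wh g_i^{-1},\qquad\Phi_i:=\RR_i'\,\phi_{f_i}^{-1}\,\RR_i'^{\,-1}\,\phi_{f_i}.\]
The path $u\mapsto\RR_i'\phi_{f_i}^{-u}\RR_i'^{\,-1}\phi_{f_i}^u$ is generated by a difference of two pull-backs of $f_i$. This difference vanishes outside a compact set. Hence $\Phi_i\in\Ham(M')$ and $\|\Phi_i\|\le4\eta$.

By the first inequality in (\ref{eq:g}), the set $\wh g_i^{-1}\phi_{f_i}(\VV)$ lies in $\{y<-\frac78\}$, where $\RR_i$ is the identity. Hence $\RR_i'$ fixes $\phi_{f_i}(\VV)$ pointwise, and therefore
\[\Phi_i=\RR_i'\quad\text{on }\VV.\]
Furthermore, $\Phi_i$ is supported in $M_i'$. So $\Phi:=\Phi_1\Phi_2$ agrees with $\Phi_i$ on the closure of $M_i'$. There only the $i$-th summand of $F$ can be nonzero.

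Let $\mathbf z=(x,q,p,t,\tau)\in\VV$ lie in this closure, and suppose that $\Phi(\mathbf z)\in N'$. Since $\wh g_i$ preserves $N'$, we get $\RR_i(g_i^{-1}x,q,p,t,\tau)\in N'$. Lemma \ref{le:push} gives
\[\tau\ge h\big(y(g_i^{-1}x)\big)\,b_i(q,t)-\kappa\ge F-\kappa.\]
By (\ref{eq:below}), it follows that $\mathbf z\notin\phi_G^s(V\x C)$. Thus $\Psi:=\Phi\,\phi_G^s$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]\setcounter{claim}{0}
We carry out the above constructions with $m:=n-k$.

\begin{claim}\label{claim:wl} $N'$ is weightless in $M'$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:wl}]
Let $V\sub\Omega\x D$ be a compact neighbourhood of $(x_*,z_*)$. Choose a function $K$ supported in $V$ such that $\phi_K(x_*,z_*)\notin N_0$. For a cut-off function $\chi(\tau)$ equal to $1$ near $0$ we have
\[\phi_{\chi K}(N')=\phi_K(N_0)\x C.\]
So the number $\delta_{N'}(\phi_{\chi K})$ does not depend on $\chi$. Let $\eta>0$ and let $\Psi$ be as in Lemma \ref{le:disj}. If $\chi$ has small support, then $\Psi(\supp\chi K)$ misses $N'$. Then $\Psi\phi_{\chi K}\Psi^{-1}$ fixes $N'$, and $\delta_{N'}(\phi_{\chi K})\le18\eta$. As $\eta$ is arbitrary, this number is zero.

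Hence $R:=R_{N'}$ misses $\{(x_*,z_*)\}\x C$. Being compact, it misses $\{(x,z_*)\}\x C$ for all $x$ near $x_*$. It is invariant under the maps $\wh g$, and $\Gamma$ has dense orbits. Therefore $R$ misses $T\x\{z_*\}\x C$.

Since $R$ is a union of leaves, Proposition \ref{prop:model}(iv) implies that $R\sub Z\x C$. Lemma \ref{le:R}(iii), applied to $\chi(\tau)H_j$ and $O\x\D$, shows that $R=\emptyset$. The claim now follows from Lemma \ref{le:R}(ii).
\end{proof}

Consider the coisotropic submanifold
\[P:=S^{2m+1}\x W\x\D\x(S^1)^{k-4}\sub\C^{m+1}\x\R^6\x\C^{k-4}=\R^{2n}\]
and its reduction map $\pi:P\to M'$. The set $\wh N:=\pi^{-1}(N')$ is a closed connected coisotropic submanifold of codimension $1+3+(k-4)=k$. It is transversely analytic, since it submerses onto $N_0$ preserving the two-forms.

Fix an open ball $B\sub\R^{2n}$ containing $\overline P$. For a compactly supported Hamiltonian $H$ on $M'$, we extend $H\circ\pi$ radially and cut it off near the spheres. This gives a compactly supported Hamiltonian on $B$ with the same oscillation. Its flow preserves $P$ and covers the flow of $H$.

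Let $\phi\in\Ham(M')$ displace $N'$. By Claim \ref{claim:wl} and the lifting just described, elements of $\Ham(B)$ of arbitrarily small norm map $\wh N$ onto the fixed set $\pi^{-1}(\phi(N'))$, which is disjoint from $\wh N$. The existence of such a set is preserved under Hamiltonian diffeomorphisms of $B$. By Theorem \ref{thm:analytic}, we may therefore assume that $\wh N$ is analytic.

Finally we rescale $B$ and embed it in $U$ by an analytic Darboux chart. Let $N$ be the image of $\wh N$. Extending by the identity, we obtain $\psi\in\Ham(M)$ with $\psi(N)\cap N=\emptyset$ and $\delta_N(\psi)=0$. Hence $e(N)=0$, and $N$ is weightless by Lemma \ref{le:R}(ii).
\end{proof}

\begin{Rmk}[codimension three]
Applying Theorem \ref{thm:analytic} directly to $N'$ gives the examples in $\C P^m\x\R^6$ mentioned in the introduction.
\end{Rmk}

\appendix
\section{Auxiliary results}

The following lemma entered the proof of Theorem \ref{thm:analytic}. It relies on two classical facts about analytic manifolds, which follow from \cite{Ca,Gr}. First, smooth maps can be $C^\infty$-approximated by analytic maps near compact sets. Second, analytic forms compute de Rham cohomology. A similar use of Moser's method appears in \cite{KL}.

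\begin{lemma}[analytic Lagrangian submanifolds]\label{le:Lag}
Let $L$ be a closed smooth Lagrangian submanifold of an analytic symplectic manifold. In a given Weinstein neighbourhood of $L$ there are arbitrarily $C^1$-small exact one-forms whose graphs are analytic submanifolds.
\end{lemma}

\begin{proof}
Let $\lambda$ be the primitive of the symplectic form on the neighbourhood that is, up to sign, the canonical one-form. By the second fact there is an analytic one-form $\lambda_0$ such that $\lambda_0-\lambda=df$. We subtract the differential of an analytic approximation of $f$. Thus we may assume that $\lambda_0$ is $C^\infty$-close to $\lambda$ on a fixed compact neighbourhood of $L$.

Give $L$ an analytic structure. Approximate its inclusion and the bundle projection by analytic maps $j$ and $\pi$. Replacing $j$ by $j\circ(\pi\circ j)^{-1}$, we get $\pi\circ j=\id$. The form $\beta:=j^*\lambda_0$ is analytic and small. So for $t\in[0,1]$ the differential of $\lambda_t:=\lambda_0-t\pi^*\beta$ is symplectic near $L$, and $j^*\lambda_1=0$.

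Let $\psi_t$ be the flow of the vector field $X_t$ defined by $d\lambda_t(X_t,\cdot)=\pi^*\beta$. It is analytic and close to the identity, and $\psi_1^*\lambda_1-\lambda_0$ is exact. Hence $\psi_1^{-1}\circ j$ is an analytic embedding, close to the inclusion, that pulls $\lambda$ back to an exact form. Its image is the required graph.
\end{proof}

The last lemma entered the proof of Proposition \ref{prop:model}.

\begin{lemma}[a surface with three planar ends]\label{le:surface}
There are compact connected nonorientable Lagrangian surfaces $\Sigma\sub\{|z|\ge1\}\sub\C^2$ of arbitrarily large genus, with boundary on the unit sphere, such that
\[\Sigma\cap\{|z|\le2\}=(\Pi_1\cup\Pi_2\cup\Pi_3)\cap\{1\le|z|\le2\}.\]
\end{lemma}

\begin{proof}
By A.~Givental \cite{Giv}, $\C^2$ contains closed connected nonorientable Lagrangian surfaces of arbitrarily large genus. After a Hamiltonian diffeomorphism, such a surface $K$ agrees with $\R^2$ near $0$. The surfaces $K_j:=e^{\mathrm ij\pi/3}K$ agree near $0$ with the pairwise transverse planes $\Pi_j$. We perturb them away from $0$ so that all their other intersections are transverse double points.

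Intersection numbers of closed surfaces in $\C^2$ vanish modulo $2$. Hence any two of the $K_j$ also meet away from $0$. We perform Lagrangian surgery \cite{PoSurg} at every double point other than $0$. This replaces two small disks by an embedded Lagrangian annulus. We then remove a small ball around $0$ and rescale. The result is connected and contains a copy of $K$ with finitely many disks removed.
\end{proof}

\begin{thebibliography}{BGK}

\bibitem[Ba]{Ba} A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).

\bibitem[BGK]{BGK} A.~Bolsinov, L.~Guglielmi, E.~Kudryavtseva, \emph{Symplectic invariants for parabolic orbits and cusp singularities of integrable systems with two degrees of freedom}, arXiv:1802.09910.

\bibitem[Ca]{Ca} H.~Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France 85 (1957).

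\bibitem[Ch1]{Ch1} Yu.~V.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998).

\bibitem[Ch2]{Ch2} Yu.~V.~Chekanov, \emph{Invariant Finsler metrics on the space of Lagrangian embeddings}, Math. Z. 234 (2000).

\bibitem[EP]{EP} Ya.~Eliashberg, L.~Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. 4 (1993).

\bibitem[Gi]{Gi} V.~L.~Ginzburg, \emph{Coisotropic intersections}, Duke Math. J. 140 (2007).

\bibitem[GG]{GG} V.~L.~Ginzburg, B.~Z.~G\"urel, \emph{Fragility and persistence of leafwise intersections}, Math. Z. 280 (2015).

\bibitem[Giv]{Giv} A.~B.~Givental, \emph{Lagrangian imbeddings of surfaces and the open Whitney umbrella}, Funct. Anal. Appl. 20 (1986).

\bibitem[Gr]{Gr} H.~Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

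\bibitem[Ha]{Ha} A.~Haefliger, \emph{Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"ides}, Comment. Math. Helv. 32 (1958).

\bibitem[Ho]{Ho} H.~Hofer, \emph{Estimates for the energy of a symplectic map}, Comment. Math. Helv. 68 (1993).

\bibitem[Ke]{Ke} E.~Kerman, \emph{Displacement energy of coisotropic submanifolds and Hofer's geometry}, J. Mod. Dyn. 2 (2008).

\bibitem[KL]{KL} F.~Kutzschebauch, F.~Loose, \emph{Real analytic structures on a symplectic manifold}, Proc. Amer. Math. Soc. 128 (2000).

\bibitem[LM]{LM} F.~Lalonde, D.~McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995).

\bibitem[No]{No} S.~P.~Novikov, \emph{The topology of foliations}, Trudy Moskov. Mat. Obshch. 14 (1965).

\bibitem[Po1]{PoSurg} L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991).

\bibitem[Po2]{PoDiam} L.~Polterovich, \emph{Hofer's diameter and Lagrangian intersections}, Int. Math. Res. Not. (1998).

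\bibitem[Us1]{UsDepth} M.~Usher, \emph{Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds}, Israel J. Math. 184 (2011).

\bibitem[Us2]{UsSub} M.~Usher, \emph{Submanifolds and the Hofer norm}, J. Eur. Math. Soc. 16 (2014); arXiv:1201.2926.

\bibitem[Zi1]{ZiCoiso} F.~Ziltener, \emph{Coisotropic submanifolds, leafwise fixed points, and presymplectic embeddings}, J. Symplectic Geom. 8 (2010).

\bibitem[Zi2]{ZiC0} F.~Ziltener, \emph{Leafwise fixed points for $C^0$-small Hamiltonian flows}, Int. Math. Res. Not. (2019); arXiv:1408.4578.

\end{thebibliography}

\end{document}
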